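# The local index formula for compact quantum groups of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Connes showed that the Connes–Moscovici local index theorem applies to $SU_q(2)$, and that the index is computed by an explicit cyclic 1-cocycle. We prove both statements for the Neshveyev–Tuset Dirac operator on the $q$-deformation of every simply connected simple compact Lie group. The explicit cocycle has degree equal to the rank, and this degree is the least possible.

## 1. Introduction

Let $G$ be a simply connected simple compact Lie group with maximal torus $T$, rank $r$ and dimension $d=r+2N$. Let $0<q<1$.

### Previous results

Connes [C] studied the Chakraborty–Pal spectral triple [CP] on $SU_q(2)$. He proved that its dimension spectrum is discrete. His main result (Theorem 5 of [C]) identifies the local index cocycle with an explicit cyclic 1-cocycle. The isospectral triple on $SU_q(2)$ was treated in [SDLSV]. Pal and Sundar [PS] computed the dimension spectrum of the odd quantum spheres, and Chakraborty and Saurabh [CS] treated quantum double suspensions. These works use explicit formulas for the generators.

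For general $G$, Neshveyev and Tuset constructed an equivariant isospectral triple $(\mathbb C[G_q],\mathcal H,D)$ [NT1] and identified its K-homology class [NT2]; see also [Ha]. Their operator is defined through a non-explicit Drinfeld twist. To my knowledge, neither the meromorphic continuation of its zeta functions nor an analogue of Connes' cocycle was known for any $G$ of rank at least 2.

### New results

Let $V$ be the sum of the trivial and the fundamental modules. Let $\mathcal O_L$ be the span of the matrix coefficients of $V^{\otimes L}$. Put $\|a\|_1=\|a\|+\|[D,a]\|$ and
$$\mathcal A=\Big\{\sum_{L\ge1} a_L:\ a_L\in\mathcal O_L,\ \|a_L\|_1=O(L^{-p})\text{ for all }p\Big\}.$$
Write $\delta=[|D|,\cdot\,]$ and $\nabla=[D^2,\cdot\,]$. Let $\gamma$ be the grading, with $\gamma=1$ if $d$ is odd.

**Theorem A.** *$\mathcal A$ is a Fréchet $*$-algebra, closed under holomorphic functional calculus in $C(G_q)$, and $(\mathcal A,\mathcal H,D)$ is regular. Let $b$ lie in the algebra generated by $\gamma$, $\operatorname{sign}D$ and all $\delta^k(a)$, $\delta^k([D,a])$ with $a\in\mathcal A$. Then $\zeta_b(s)=\operatorname{Tr}(b|D|^{-s})$ extends meromorphically to $\mathbb C$. Its poles lie in $\{d,d-1,d-2,\dots\}$ and have order at most $r$.*

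Regularity is elementary; the content is the continuation. By the local index theorem [CM], in the form of [H], the Chern character of $D$ is therefore represented by
$$\varphi^{CM}_n(a_0,\dots,a_n)=\sum_kc_{n,k}\operatorname*{Res}_{s=0}\Gamma(s+|k|+\tfrac n2)\operatorname{Tr}\big(\gamma a_0\nabla^{k_1}[D,a_1]\cdots\nabla^{k_n}[D,a_n]\,|D|^{-n-2|k|-2s}\big),$$
where the $c_{n,k}$ are universal constants.

We now define the explicit cocycle. Identify the weight lattice $P$ with $\mathbb Z^r$ by $\eta_i=\langle\eta,\alpha_i^\vee\rangle$. The *weight* of a matrix coefficient $t_{u,v}=\langle\,\cdot\,v,u\rangle$ is the weight of $v$.

Let $\pi_i$ be Soibelman's representation on $\ell^2(\mathbb N)$. It is restriction to the $i$-th $SU_{q_i}(2)$, where $q_i=q^{(\alpha_i,\alpha_i)/2}$, followed by
$$t_{++}e_n=(1-q_i^{2n})^{1/2}e_{n-1},\qquad t_{-+}e_n=-q_i^ne_n.$$
Fix a reduced word $w_0=s_{i_1}\cdots s_{i_N}$ for the longest Weyl group element, and put $\pi=\pi_{i_1}\otimes\dots\otimes\pi_{i_N}$.

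If $f(n)$ is a polynomial plus a rapidly decreasing sequence, let $\sum^{\rm reg}_{n\le m}f(n)$ be the polynomial in $m$ that differs from $\sum_{n=0}^mf(n)$ by $o(1)$. For $a$ of weight zero and $\eta\in\mathbb R^r$ put
$$\tau_\eta(a)=\sum^{\rm reg}_{n_N\le m_N}\cdots\sum^{\rm reg}_{n_1\le m_1}\langle\pi(a)e_n,e_n\rangle ,$$
where
$$\eta^{(N)}=\eta,\qquad m_k=\eta^{(k)}_{i_k},\qquad \eta^{(k-1)}=s_{i_k}\eta^{(k)}+n_k\alpha_{i_k}.$$
This is a polynomial in $\eta$. Set $\tau_\eta=0$ on nonzero weights. For $a_j$ of weight $\nu_j$, put $v_j=\nu_j+\dots+\nu_r$ and integrate over the oriented simplex:
$$\chi(a_0,\dots,a_r)=\int_{[v_0,\dots,v_r]}\tau_\eta(a_0\cdots a_r)\,d\eta_1\wedge\dots\wedge d\eta_r .$$

**Theorem B.** *$\chi$ extends to a continuous cyclic $r$-cocycle on $\mathcal A$. Up to one overall sign, the index pairing of $D$ with $K_*(C(G_q))$, which is also the pairing of $\varphi^{CM}$, is given on projections $e$ and unitaries $u$ over $\mathcal A$ by*
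$$\operatorname{Ind}_D[e]=(2\pi i)^m\frac{(2m)!}{m!}\,\chi(e,\dots,e)\qquad(r=2m),$$
$$\operatorname{Ind}_D[u]=(2\pi i)^m\,m!\;\chi(u^{-1},u,\dots,u^{-1},u)\qquad(r=2m+1).$$
*No continuous cyclic cocycle on $\mathcal A$ of degree less than $r$ computes this pairing.*

For $SU_q(2)$ one has $\tau_\eta=\tau_0^C+\eta\tau_1^C$ on weight zero, where $\tau_0^C,\tau_1^C$ are Connes' two functionals. So for $a_1$ of weight $\nu$,
$$\chi(a_0,a_1)=\nu\,\tau^C_0(a_0a_1)+\tfrac12\nu^2\,\tau^C_1(a_0a_1).$$
Up to normalisations and the symmetry $\beta\leftrightarrow\beta^*$, this is the cocycle of [C, Theorem 5], including its second-derivative term.

Theorem B identifies $\chi$ with $\varphi^{CM}$ as functionals on K-theory. I do not prove that they are cohomologous, nor construct an analogue of Connes' $\eta$-cochain. I also do not decide whether multiple poles occur.

To prove Theorem A, we split each trace into two parts. One is rational in $q^\lambda$ (§4). The other is governed by the Knizhnik–Zamolodchikov (KZ) equation and is smooth in the ratios of the $\lambda_i$ (§5).

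## 2. Preliminaries

We write poly$(\cdot)$ for a polynomial bound. Its coefficients may depend on $G$, $q$, any displayed subscript and the shape of the word $b$, but on nothing else.

### Coordinates of intertwiners

We use the conventions of [NT3]:
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad F_i^*=K_i^{-1}E_i.$$
Let $\xi_\lambda\in V_\lambda$ be a unit highest weight vector. Let $\iota:V_{\lambda+\omega}\to V_\lambda\otimes V_\omega$ be the intertwiner with $\iota\xi_{\lambda+\omega}=\xi_\lambda\otimes\xi_\omega$. This subsection applies equally in the classical case $q=1$.

The *coordinate* of an intertwiner $f:V_\mu\to V_\lambda\otimes W$ is $\langle f\rangle=(\xi_\lambda^*\otimes1)f\xi_\mu$. This is the "expectation value" of [EV]. The standard presentation of $V_\lambda$ shows that $f\mapsto\langle f\rangle$ is a bijection onto
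$$\{w\in W[\mu-\lambda]:E_i^{\lambda_i+1}w=0\text{ for all }i\}.$$

The *transport* of $f$ by $\omega$ is $(\iota^*\otimes1)(1\otimes f)\iota:V_{\omega+\mu}\to V_{\omega+\lambda}\otimes W$. It has the same coordinate as $f$ and no larger norm. For fixed $W$, every $f$ is a transport from one of finitely many $\lambda$. Hence
$$\|\langle f\rangle\|\le\|f\|\le C_W\|\langle f\rangle\|.\tag{1}$$
The mirror statements hold for $W\otimes V_\lambda$.

A *box of level $m$* is a subset of $\mathbb N^r$ on which each coordinate is either *fixed* at a value less than $m$, or *free*, ranging over $[m,\infty)$. The $(m+1)^r$ boxes partition the set $P_+$ of dominant weights.

### The Dirac operator

Let $\Omega\in\mathfrak g\otimes\mathfrak g$ be the invariant tensor. For isotypic $W$, it acts on $V_{\lambda+\eta}\subset W\otimes V_\lambda$ by
$$a^W_\eta(\lambda)=(\lambda,\eta)+\tfrac12\big((\eta,\eta+2\rho)-\mathrm{Cas}_W\big).$$

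We recall the following from [NT1, §§1–2]. Classical and quantum modules are identified as Hilbert spaces. There is a unitary twist $\mathcal F$ such that $f\mapsto\mathcal Ff$ is a bijection from classical to quantum intertwiners $V_\mu\to W\otimes W'$. The $R$-matrix is $\mathcal R=\mathcal F_{21}q^\Omega\mathcal F^*$.

The associator of $\mathcal F$ is $\Phi=G_1^{-1}G_0$. Here $G_0\sim x^{\hbar\Omega_{12}}$ at $0$ and $G_1\sim(1-x)^{\hbar\Omega_{23}}$ at $1$ are solutions of
$$G'=\hbar\Big(\frac{\Omega_{12}}x+\frac{\Omega_{23}}{x-1}\Big)G,\qquad\hbar=\frac{\log q}{\pi i}\in i\mathbb R .$$
Concretely, for classical intertwiners $\phi:V_{\lambda'}\to W\otimes V_\lambda$, $\psi:V_{\mu'}\to W\otimes V_\mu$ and $f:V_\mu\to V_\lambda\otimes W'$,
$$((\mathcal F\phi)^*\otimes1)(1\otimes\mathcal Ff)\mathcal F\psi=\mathcal F(\phi^*\otimes1)\Phi^{-1}(1\otimes f)\psi.\tag{2}$$

On a one-dimensional multiplicity space $G_0=G_1$, so $\Phi=1$. The phases relating $\mathcal F\iota^{cl}$ to $\iota$ therefore form a 2-cocycle on $P_+$. The formula for $\mathcal R$ shows that it is symmetric, so it is a coboundary. After rescaling the quantum vectors $\xi_\lambda$, we may assume $\mathcal F\iota^{cl}=\iota$.

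The spinor module $S$ is a multiple of $V_\rho$. We have $\mathcal H=L^2(G_q)\otimes S=\bigoplus_{\lambda,\nu}\mathcal H(\lambda,\nu)$, where $\nu$ runs over the weights of $S$ and
$$\mathcal H(\lambda,\nu)=\bar V_\lambda\otimes M(\lambda,\nu)\otimes V_{\lambda+\nu},\qquad M(\lambda,\nu)=\operatorname{Hom}(V_{\lambda+\nu},V_\lambda\otimes S).$$
The operator $D$ acts on $M(\lambda,\nu)$ by $\mathcal Ff\mapsto\mathcal F\mathcal Df$, where $\mathcal D\in(\mathbb C\oplus\mathfrak g)\otimes\operatorname{End}S$ is the classical Dirac element. On this block $D^2$ is the scalar
$$Q_\nu(\lambda)=\tfrac12|\lambda+\rho|^2+\tfrac12|\lambda+\nu+\rho|^2-\tfrac14|\rho|^2\ \ge\ \tfrac14|\lambda+\rho|^2 .$$
The main theorem of [NT1] says that $[D,a]$ is bounded for $a\in\mathbb C[G_q]$.

### The smooth algebra

An element $a\in\mathcal O_L$ is a sum of poly$(L)$ components, each mapping $\mathcal H(\lambda,\nu)$ to $\mathcal H(\lambda+\eta,\nu')$ for fixed $\nu,\nu',\eta$ with $|\eta|=O(L)$. Taking a component is a contraction that commutes with $[D,\cdot\,]$. On a component, $\delta$ is multiplication by a function of size $O(L)$. So
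$$\|\delta^k(a)\|+\|\delta^k([D,a])\|\le\mathrm{poly}_k(L)\|a\|_1 .\tag{3}$$
This proves regularity.

The seminorms $\|a\|_1$ and $\sup_LL^p\operatorname{dist}_{\|\cdot\|_1}(a,\mathcal O_L)$ make $\mathcal A$ a Fréchet $*$-algebra. The right action of $T$ is $\|\cdot\|_1$-isometric, by equivariance of $D$, and is smooth on $\mathcal A$.

Let $a\in\mathcal A$ have $\|a\|<1$ and partial sums $b_L\in\mathcal O_L$. Since $\|b^k\|_1\le k\|b\|^{k-1}\|b\|_1$, the elements $\sum_{k\le L}b_L^k\in\mathcal O_{L^2}$ converge rapidly in $\|\cdot\|_1$ to $(1-a)^{-1}$. So $(1-a)^{-1}\in\mathcal A$. By density $\mathcal A$ is inverse-closed, and hence closed under holomorphic functional calculus.

## 3. Two analytic lemmas

Choose a positive integer $\kappa$ with $\kappa(P,P)\subset\mathbb Z$, and put $x_i=q^{\lambda_i/\kappa}$. Consider a family of functions $c$ on boxes of level $O(L)$. Call it *rational* if $c=p(\lambda,x)/g(x)$, where

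- $p$ is a polynomial in $\lambda$ and $x^{\pm1}$, and $g$ is a polynomial in $x$, both of degree at most poly$(L)$;
- $e^{-\mathrm{poly}(L)}\le|g|\le e^{\mathrm{poly}(L)}$ on the box.

**Lemma 1.** *Let $c$ be rational, with $|c(\lambda)|\le\mathrm{poly}(L)(1+|\lambda|)^h$ for a fixed $h$. Then no negative power of a free $x_j$ occurs in $p$. Let $\Pi_j$ be the substitution $x_j=0$. For each set $I$ of coordinates containing the fixed ones, put*
$$c_I=\prod_{i\in I\text{ free}}(1-\Pi_i)\prod_{j\notin I}\Pi_j\,c .$$
*Then $c=\sum_Ic_I$, and*
$$c_I=\sum_{|k|\le h}c_{I,k}(\lambda_I)\,\lambda_{I^c}^k,\qquad|c_{I,k}(\lambda_I)|\le\mathrm{poly}_l(L)\,(1+|\lambda_I|)^{-l}\quad\text{for all }l.$$

*Proof.* We may discard the fixed coordinates and translate the box to the origin. Polynomial growth excludes negative powers.

Interpolate $p$ and $g$ on a cube of side poly$(L)$. In each variable this is a confluent Vandermonde system with nodes $q^{j/\kappa}$, whose determinant has modulus at least $e^{-\mathrm{poly}(L)}$. By Cramer's rule, the coefficients of $p$ and $g$ are at most $e^{\mathrm{poly}(L)}$.

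For a set $K$ of coordinates, write $\Pi_K=\prod_{j\in K}\Pi_j$. Taking limits gives $|\Pi_Kg|\ge e^{-\mathrm{poly}(L)}$. Hence
$$|c-\Pi_Kc|\le e^{\mathrm{poly}(L)}(1+|\lambda|)^{\mathrm{poly}(L)}\max_{j\in K}x_j .$$
It follows that $\Pi_Kc$, which is a polynomial in $\lambda_K$, has degree at most $h$. Interpolate it on $\{R,\dots,R+h\}^K$, with $R=\mathrm{poly}(L,|\lambda_{K^c}|)$ so large that the error above is at most 1. This bounds its coefficients by $\mathrm{poly}(L,|\lambda_{K^c}|)$. Thus
$$|c_{I,k}|\le\mathrm{poly}(L,|\lambda_I|).$$

On the other hand, write $c_I$ over the denominator $\prod_{K\supset I^c}\Pi_Kg$. Its numerator is divisible by $\prod_{i\in I}x_i$. Thus
$$|c_{I,k}|\le e^{\mathrm{poly}(L)}q^{|\lambda_I|/2\kappa}.$$
Use the first bound for $|\lambda_I|\le\mathrm{poly}(L)$ and the second beyond. ∎

**Lemma 2.** *For $g\in C^\infty([0,1]^k)$, the series*
$$Z_k(g,s)=\sum_{1\le n_1<\dots<n_k}g\Big(\frac1{n_1},\frac{n_1}{n_2},\dots,\frac{n_{k-1}}{n_k}\Big)n_k^{-s}$$
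*extends to a meromorphic family of continuous functionals of $g$. Its poles are integers and have order at most $k$.*

*Proof.* Let $m=n_{k-1}$, let $z'$ denote the first $k-1$ arguments, and put $f(t)=g(z',1/t)t^{-s}$. The Euler–Maclaurin formula gives
$$\sum_{n>m}g(z',m/n)n^{-s}=m^{1-s}\int_0^1g(z',u)u^{s-2}du+\sum_{j<K}c_jm^{-s-j}f^{(j)}(1)+O(m^{1-K-\operatorname{Re}s}).$$
The integral is meromorphic with values in smooth functions of $z'$, and has simple poles at $1,0,-1,\dots$. The remainder is holomorphic for $\operatorname{Re}s>1-K$ and is controlled by a seminorm of $g$. Its sum over $n_1,\dots,n_{k-1}$ converges for $\operatorname{Re}s>k-K$.

Apply induction to the other terms and let $K\to\infty$. For $k=1$, take $m=1$ and add the term $n=1$. ∎

## 4. The rational part of a trace

**Lemma 3.** *Let $W=V^{\otimes L}$. On each box of a suitable level $O(L)$ there is a rational matrix function $\Psi$, without negative powers of the free $x_j$, such that*
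$$(\mathrm{id}\otimes\operatorname{Tr})\Theta=\Psi(\lambda)\langle\Theta\rangle\quad\text{for all intertwiners }\Theta:V_\lambda\to W\otimes V_\lambda .$$

*Proof.* We first show that if $y$ is a word of length $l$ in $E_i,F_i,K_{\pm\omega_i}$, then $\operatorname{Tr}_{V_\lambda}y$ is a polynomial in $\lambda$ and $x^{\pm1}$ of degree $O(l)$.

Put $T_t(y)=\operatorname{Tr}(ye^{t\rho})$, viewing $\rho$ in the Cartan subalgebra. It suffices to treat $y=y_-K_\sigma y_+$, where $y_-$ is a word in the $F_i$ and $y_+$ is a word in the $E_i$ of weight $\beta$. If $\beta\ne0$, cyclicity of the trace gives
$$(1-q^{-(\sigma,\beta)}e^{-t(\rho,\beta)})\,T_t(y)=e^{-t(\rho,\beta)}\,T_t(\text{terms with fewer }E\text{'s}).$$
By induction, $T_t(y)$ is a combination of characters $T_t(K_\sigma)$ with $|\sigma|=O(l)$. The coefficients are independent of $\lambda$ and have poles of order $O(l)$ at $t=0$. Insert Weyl's character formula and take the constant term in $t$. This proves the claim.

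Now choose the level $m$ so that $E_i^{m+1}W=0$ for all $i$. Let $\omega$ be the least point of the box and write $\lambda=\omega+\lambda'$. Then $\Theta$ is the transport of the map $\Theta_0:V_\omega\to W\otimes V_\omega$ with the same coordinate. So
$$(\mathrm{id}\otimes\operatorname{Tr})\Theta=(\mathrm{id}\otimes\operatorname{Tr}_{V_\omega\otimes V_{\lambda'}})\big((\Theta_0\otimes1)\iota\iota^*\big).$$
With $a_\eta=a_\eta^{V_\omega}(\lambda')$, we have
$$\iota\iota^*=\prod_{\eta\ne\omega}\frac{\mathcal R_{21}\mathcal R-q^{2a_\eta}}{q^{2a_\omega}-q^{2a_\eta}},$$
where $\eta$ runs over the poly$(L)$ weights of $V_\omega$.

The $V_\omega$-matrix entries of the numerator are combinations of words of length poly$(L)$, so the claim applies to them. The denominator is a monomial times $\prod(1-q^{2(a_\omega-a_\eta)})$, and $a_\omega-a_\eta\ge(\lambda'+\rho,\omega-\eta)\ge1$. Hence $\Psi$ is rational. By (1) it grows polynomially in $\lambda$, which excludes negative powers. ∎

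Put $\mathsf x_i=q^{(\lambda,\alpha_i)}$, a positive power of $x_i$. On $V_\lambda$ define $\mathsf f_i=\mathsf x_iF_i$ and $\mathsf e_i=\mathsf f_i^*$. This is the rescaling that leads to Kashiwara's boson algebra. One has
$$\mathsf e_i\mathsf f_j-q^{(\alpha_i,\alpha_j)}\mathsf f_j\mathsf e_i=\delta_{ij}\frac{\mathsf x_i^2-q^{2(\beta,\alpha_i)}}{q_i-q_i^{-1}}\quad\text{on }V_\lambda[\lambda-\beta].\tag{4}$$
Write $\mathsf f_a$ for a word in the $\mathsf f_i$.

**Lemma 4.** *On each box of a suitable fixed level, $\operatorname{Hom}(V_{\lambda+\eta},V\otimes V_\lambda)$ has an orthogonal basis of maps $\phi$ with*
$$\phi\,\xi_{\lambda+\eta}=\sum_av_a(\lambda)\otimes\mathsf f_a\xi_\lambda .$$
*The sum is over a fixed finite set of words. The functions $v_a$ and $\|\phi\|^{-2}$ are quotients of polynomials in $x$, with denominators bounded away from zero on the box.*

*Proof.* By (4), the Gram matrix of the vectors $\mathsf f_a\xi_\lambda$, for words of a given weight, is polynomial in $x$. It increases with $\lambda$, because the contraction $(1\otimes\xi_\omega^*)\iota$ sends $\mathsf f_a\xi_{\lambda+\omega}$ to $\mathsf f_a\xi_\lambda$. Its kernel therefore decreases, and by Dickson's lemma is constant on boxes of large level. So on each such box a fixed set of words gives a basis whose Gram matrix is bounded below. Only finitely many weights are needed.

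A singular vector $s\in V\otimes V_\lambda$ satisfies $(1\otimes E_i)s=-(K_i^{-1}E_i\otimes1)s$. Hence $(1\otimes(\mathsf f_a\xi_\lambda)^*)s$ is obtained from the coordinate of $s$ by a matrix independent of $\lambda$. Inverting the Gram matrix gives the $v_a$. Finally apply Gram–Schmidt without normalising; its denominators are bounded below by (1). ∎

Fix $n$, and let $k$ run over $\mathbb Z/n$. Take $a_k\in\mathcal O_L$ with $\|a_k\|\le1$, weights $\nu_k$ of $S$, and $\lambda^k=\lambda+\eta_k$ with $|\eta_k|=O(L)$. On boxes of a suitable level $O(L)$, the coordinate space $Y_k\subset S$ of $M(\lambda^k,\nu_k)$ is constant.

Regard $X_k\in\operatorname{End}M(\lambda^k,\nu_k)$ as an operator on $\mathcal H$ supported on one block. Let $\tilde X_k:S\to Y_k$ be any extension of its coordinate form. Let $\mathfrak U_I\subset\operatorname{End}S$ be the algebra generated by all $K_j^{\pm1}$ and by the $E_i,F_i$ with $i\in I$.

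**Proposition 5.** *On each such box there is a function $c(\lambda)\in\bigotimes_k\operatorname{Hom}(Y_{k+1},Y_k)$ such that $\operatorname{Tr}(X_1a_1\cdots X_na_n)$ is the value at $c(\lambda)$ of the functional*
$$y_1\otimes\dots\otimes y_n\mapsto\operatorname{tr}_S(\tilde X_1y_1\cdots\tilde X_ny_n).$$
*The function $c$ satisfies the hypotheses of Lemma 1 with $h=2N$. The values of $c_I$ are restrictions of elements of $\mathfrak U_I^{\otimes n}$.*

*Proof.* The function $c$ exists by multilinearity. By (1) it is bounded by a constant times $\dim\mathcal H(\lambda^1,\nu_1)$, which gives $h=2N$.

For $\phi:V_{\lambda'}\to V\otimes V_\lambda$ write $\phi_u=\phi^*(u\otimes\cdot)$. Multiplying matrix coefficients gives, for $u,v\in V$,
$$t_{u,v}=\sum_{\phi,\psi}\|\phi\|^{-2}\|\psi\|^{-2}\ \bar\phi_u\otimes J_{\phi\psi}\otimes\psi_v,\qquad J_{\phi\psi}f=(\phi^*\otimes1)(1\otimes f)\psi.\tag{5}$$
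Here $\phi$ and $\psi$ run over the bases of Lemma 4 at $\lambda$ and at $\mu=\lambda+\nu$.

Each $a_k$ is a combination of products of $L$ such coefficients. So $c$ is a sum of terms, each consisting of products of $J$'s, the trace of a product of $\bar\phi_u$'s, the trace of a product of $\psi_v$'s, and the normalising factors.

*The two traces.* Lemma 3 computes them from the coordinate of a composite intertwiner $\Theta$. These coordinates satisfy
$$\langle(1\otimes\Theta')\phi\rangle=\sum_av_a\otimes q^{m_a}F_a\langle\Theta'\rangle,$$
with $m_a$ independent of $\lambda$. So both traces are rational, without negative powers.

*The operators $J$.* By Lemma 4, $\langle J_{\phi\psi}f\rangle$ is a combination of the vectors $((\mathsf f_a\xi_\lambda)^*\otimes1)f\,\mathsf f_b\xi_\mu$, with coefficients of the kind described there. We evaluate these vectors using (4) and
$$f\,\mathsf f_i=q^{(\nu,\alpha_i)}(\mathsf f_i\otimes K_i^{-1}+1\otimes\mathsf x_iF_i)f,\qquad(\mathsf e_i\otimes1)f\xi_\mu=-(1\otimes\mathsf x_iE_i)f\xi_\mu .$$
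The result is $y\langle f\rangle$, where $y$ is a fixed polynomial in $x$, $K_i^{\pm1}$, $\mathsf x_iE_i$ and $\mathsf x_iF_i$. Thus *every $E_j$ or $F_j$ is accompanied by a factor $x_j$*, and is killed by $\Pi_j$. This proves the assertion about $c_I$.

*The denominators.* Apart from those of Lemma 3, they come from a fixed finite list, translated by one of poly$(L)$ weights. Each occurs with multiplicity $O(L)$. So the terms have a common denominator of the required kind, and $c$ is rational. ∎

## 5. The KZ part

Define $U(\lambda):\langle f\rangle\mapsto\langle\mathcal Ff\rangle$ for classical intertwiners $f$ into $V_\lambda\otimes S$. It maps the classical coordinate space in $S$ onto the quantum one and preserves weights. By (1), $U(\lambda)^{\pm1}$ are uniformly bounded.

Fix a large $m_0$, and call $\lambda$ *deep* if all $\lambda_i\ge m_0$. For deep $\lambda$ both coordinate spaces equal $S$.

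Call a function of $\lambda$ *projectively smooth* if it equals $g(\ell_1(\lambda),\dots,\ell_k(\lambda))$, where $g\in C^\infty((\mathbb{RP}^1)^k)$ and $\ell_j=\pm(\lambda,\beta_j)+\text{const}$, with each $\beta_j$ a possibly empty sum of simple roots.

**Proposition 6.**

(a) *There are projectively smooth functions $A_i(\lambda)\in\operatorname{End}S$ with $U(\lambda+\omega_i)A_i(\lambda)=U(\lambda)$ on the classical coordinate space. For real dominant $\lambda$, one has $A_i(\lambda)=1+O(1/(1+\lambda_i))$.*

(b) *On deep weights with $\lambda_i=m_0+1$, the functions $U(\lambda+\omega_i)^{-1}F_iU(\lambda)$ and $U(\lambda+\omega_i-\alpha_i)^{-1}E_iU(\lambda)$ are projectively smooth.*

*Proof.* Put $W=V_{\omega_i}$. Work on the classical singular vectors of weight $\lambda+\theta$ in $W\otimes V_\lambda\otimes S$. Let $A=\Omega_{12}$, $B=\Omega_{23}$ and $C=\Omega_{13}$. Their sum is a scalar $z$.

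*A series for $\Phi$.* Write $G_0(x)=H_A(x)x^{\hbar A}(1-x)^{\hbar(z-A)}$. Then $H_A$ is holomorphic and invertible in the unit disc, $H_A(0)=1$, and
$$x(1-x)H_A'=\hbar[A,H_A]+\hbar xCH_A .$$
Treat $G_1(1-x)$ in the same way, with $B$ in place of $A$. At $x=\frac12$ the power factors cancel, so $\Phi^{-1}=H_A(\frac12)^{-1}H_B(\frac12)$.

Let $Bs_0=bs_0$ and $p_0A=ap_0$. Taylor expansion gives
$$p_0\Phi^{-1}s_0=\Big(\sum_n2^{-n}p_n\Big)\Big(\sum_n2^{-n}s_n\Big),\tag{6}$$
where
$$s_n=(n-\hbar(B-b))^{-1}(n-1+\hbar C)s_{n-1},\qquad p_n=p_{n-1}(n-1-\hbar C)(n+\hbar(A-a))^{-1}.$$

*Smoothness of the series.* Embed the singular vectors in $(W\otimes S)[\theta]$ by applying $\xi_\lambda^*$ to the middle factor. A lowering operator on that factor is killed by $\xi_\lambda^*$. A raising operator can be moved to the outer factors. Hence $C$ becomes a constant matrix, and
$$A=\operatorname{diag}\big(a^W_\eta(\lambda)\big)-\sum_{\alpha>0}F_\alpha\otimes E_\alpha,\qquad B=\operatorname{diag}\big(a^S_{\theta-\eta}(\lambda)\big)-\sum_{\alpha>0}E_\alpha\otimes F_\alpha .$$
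Here $\eta$ is the weight in $W$, and $(E_\alpha,F_\alpha)=1$. These formulas make sense on all of $(W\otimes S)[\theta]$. The off-diagonal parts are constant and strictly triangular.

Treat the diagonal entries $\ell$ of $A-a$ and $B-b$ as independent variables in $\mathbb{RP}^1$. Since $\hbar$ is imaginary, $(n\pm\hbar\ell)^{-1}$ is smooth on $\mathbb{RP}^1$. It has modulus at most $1/n$, and its derivatives are polynomially bounded in $n$.

The resolvents are finite Neumann series in these entries. So the $n$-th step of either recursion has norm at most $1+O(1/n)$. By Leibniz's rule, every derivative of $s_n$ and $p_n$ grows polynomially in $n$. Hence both series in (6) converge in $C^\infty$.

*Application to (2).* Let $\phi$ and $\psi$ each shift the highest weight by $\omega_i$ or by $\omega_i-\alpha_i$. Take $s_0=(1\otimes f)\psi\xi$ and $p_0=(\phi\xi)^*\otimes1$. Every weight of $W$ is comparable with both $\omega_i$ and $\omega_i-\alpha_i$. So each $\ell$ has the form required for projective smoothness.

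(a) Take $\phi=\psi=\iota$. The left side of (2) is the transport of $\mathcal Ff$, and has coordinate $\langle\mathcal Ff\rangle$. In coordinates, $s_0=\xi_{\omega_i}\otimes\langle f\rangle$ and $p_0=\xi_{\omega_i}^*\otimes1$. So (6) defines the required $A_i$.

The entries $\ell$ with $\eta=\omega_i$ vanish. All the others satisfy $|\ell|\ge\lambda_i-\text{const}$. When these are set to $\infty$, both resolvents become $1/n$ times the projection onto $\xi_{\omega_i}\otimes S$. The compression of $C$ to this subspace is the scalar $c=(\omega_i,\theta-\omega_i)$. The two series then sum to $2^{-\hbar c}$ and $2^{\hbar c}$, so $A_i=1$ at this point. Smoothness gives the estimate.

(b) In both categories, define $j_\mu:V_{\mu+\omega_i-\alpha_i}\to W\otimes V_\mu$ by
$$j_\mu\xi=F_i\xi_{\omega_i}\otimes\xi_\mu+b'\,\xi_{\omega_i}\otimes F_i\xi_\mu .$$
The scalar $b'\ne0$ depends only on $\mu_i$. Write $\mathcal Fj_\mu^{cl}=u(\mu)j_\mu$.

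For $k\ne i$, mirror transport by $\omega_k$ sends $j_\mu$ to $j_{\mu+\omega_k}$ in both categories. The relevant multiplicity space in $W\otimes V_\mu\otimes V_{\omega_k}$ is one-dimensional, since $F_i\xi_{\omega_k}=0$. So $\Phi=1$ there, and $u(\mu)$ depends only on $\mu_i$.

Now take $(\phi,\psi)=(\iota,j_\mu)$ or $(j_\lambda,\iota)$ in (2). The coordinate of the left side is a nonzero multiple of $F_i\langle\mathcal Ff\rangle$ or of $E_i\langle\mathcal Ff\rangle$, respectively. For fixed $\lambda_i$ and $\nu$, this multiple is constant. So are the coordinate matrices of $\langle f\rangle\mapsto s_0$ and of $p_0$. Thus (6) proves (b). ∎

### Tame functions

Fix a box of level $m=O(L)$, a set $I$ containing its fixed coordinates, and a value of $\lambda_I$. Put $R=L+|\lambda_I|$.

Divide the range of the positive integers $\lambda_j-m+1$, $j\notin I$, into *sectors*, according to which of them are equal and how their distinct values $n_1<\dots<n_k$ are ordered. On a sector put $z=(1/n_1,n_1/n_2,\dots,n_{k-1}/n_k)$.

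Call a function *tame* if on each sector it equals $g(z)$, with $\|g\|_{C^p([0,1]^k)}\le\mathrm{poly}_p(R)$ for all $p$. Tame functions form an algebra.

Call a weight $\lambda'$ *near* $\lambda$ if

- for $j\notin I$, $\lambda_j'-\lambda_j$ is a constant in $[m_0-m,\mathrm{poly}(R)]$;
- for $i\in I$, $\lambda_i'$ is a constant in $[0,\mathrm{poly}(R)]$.

For such $\lambda'$, a fixed projectively smooth function of $\lambda'$ is tame. It suffices to check this for $1/(1+(\lambda',\beta))$. If $n_l$ is the largest variable occurring, then $(1+(\lambda',\beta))/n_l$ is a polynomial in $z$, with coefficients at most poly$(R)$, which is at least 1 on the cube. Also $1/n_l=z_1\cdots z_l$.

**Lemma 7.** *Let $\lambda',\lambda''$ be near $\lambda$, with $\lambda''$ deep. Then $U(\lambda'')^{-1}U(\lambda')$ is tame and has a tame left inverse. For $y\in\mathfrak U_I$, the function $U(\lambda'')^{-1}yU(\lambda'')$ is tame.*

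*Proof.* Suppose first that $\lambda''-\lambda'\in P_+$. Then $W=U(\lambda'')^{-1}U(\lambda')$ is the restriction, to a constant subspace, of a product of poly$(R)$ matrices $A_i$ along an increasing lattice path.

By Proposition 6(a), every product of consecutive factors is bounded on the whole cube by
$$\prod_{l\le\mathrm{poly}(R)}(1+C/l)^r=\mathrm{poly}(R).$$
So $W$ is tame, by Leibniz's rule.

At lattice points, the spectrum of $W^*W$ lies in a fixed compact interval of $(0,\infty)$, because $U^{\pm1}$ are bounded. Choose $g\in C_c^\infty(\mathbb R)$ equal to $1/t$ on this interval. Then $g(W^*W)W^*$ is a tame left inverse. The general case follows by passing through the coordinatewise maximum of $\lambda'$ and $\lambda''$.

For the last assertion it suffices to treat generators. The conjugate of $K_j$ is constant. For $E_i$ and $F_i$ with $i\in I$, replace $\lambda_i''$ by $m_0+1$. The new weight is still near $\lambda$, because $i\in I$. Apply Proposition 6(b) there, and transport back using the first assertion. ∎

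## 6. Proof of Theorem A

Let $b$ be a word in the generators, involving $a_1,\dots,a_n$. Suppose first that $a_k\in\mathcal O_L$ and $\|a_k\|\le1$.

Expand the commutators and insert the block projections. For large $\operatorname{Re}s$, this writes $\zeta_b(s)$ as a sum of poly$(L)$ series
$$\sum_\lambda\operatorname{Tr}(X_1a_1\cdots X_na_n)\,w(\lambda)\,Q_{\nu_1}(\lambda)^{-s/2}.$$
Here $\lambda^1=\lambda$, each $X_k$ is a monomial in $D$ and $\gamma$ on the block $(\lambda^k,\nu_k)$, and $w$ is a monomial in the $Q_{\nu_k}(\lambda^k)^{\pm1/2}$.

Apply Proposition 5 and Lemma 1, and choose a basis in each $\mathfrak U_I$. We are left with poly$(L)$ series of the form
$$\sum_{\lambda_I}c(\lambda_I)\sum_{\lambda_{I^c}}\lambda_{I^c}^{\,l}\operatorname{tr}_S(\tilde X_1y_1\cdots\tilde X_ny_n)\,w(\lambda)\,Q_{\nu_1}(\lambda)^{-s/2}.\tag{7}$$
The sums run over a box. We have $|l|\le2N$ and $y_k\in\mathfrak U_I$, and $|c(\lambda_I)|\le\mathrm{poly}_p(L)(1+|\lambda_I|)^{-p}$ for all $p$.

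In classical coordinates, $X_k$ is a matrix $X_k^{cl}$ that is polynomial in $\lambda^k$. This follows as for $A$ and $B$ in §5. Put
$$U_*=U(\lambda+m_0\rho),\qquad W_k=U_*^{-1}U(\lambda^k),$$
and let $W_k^-$ be the tame left inverse of $W_k$. We may take $\tilde X_k=U_*W_kX_k^{cl}W_k^-U_*^{-1}$. Then
$$\operatorname{tr}_S\prod_k\tilde X_ky_k=\operatorname{tr}_S\prod_k(W_kX_k^{cl}W_k^-)(U_*^{-1}y_kU_*).$$

On a sector with largest variable $n_*$, each $Q_{\nu_k}(\lambda^k)/n_*^2$ is a polynomial in $z$, bounded below on the cube by a positive constant. By Lemma 7, the inner summand of (7) therefore equals $g_s(z)n_*^{M-s}$. Here $M$ is an integer bounded independently of $L$. The function $g_s$ is entire in $s$ and tame, locally uniformly in $s$.

By Lemma 2, the inner sum is meromorphic, with poles of order at most $r$ at integers. Away from the poles it is locally bounded by poly$(L,|\lambda_I|)$. If $I^c$ is empty, it is entire with the same bound. The rapid decay of $c$ makes the outer sum converge. So $\zeta_b$ has the asserted continuation, and
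$$|\zeta_b(s)|\le\mathrm{poly}(L)\prod_k\|a_k\|$$
locally uniformly on $\mathbb C\setminus\mathbb Z$.

For general $a_k\in\mathcal A$, expand each as a rapidly convergent series. The last estimate and (3) let us sum the continuations, and the maximum principle preserves the bound on the pole order. Finally, $b$ is bounded and $|D|^{-s}$ is trace class for $\operatorname{Re}s>d$. So there are no poles to the right of $d$. ∎

## 7. The cocycle $\chi$

The regularised sums in $\tau_\eta$ iterate Connes' regularised trace over the twisted cubes of Grossberg and Karshon [GK].

**Lemma 8.** *$\tau_\eta$ is a polynomial of degree at most $N$ in $\eta$, whose coefficients are continuous functionals on $\mathcal A$. Moreover $\tau_\eta(1)$ is Weyl's dimension polynomial $\dim(\eta)$, and*
$$\tau_\eta(ba)=\tau_{\eta-\nu}(ab)\quad\text{for $a$ of weight }\nu.\tag{8}$$

*Proof.* For $a\in\mathcal O_L$, the function $\langle\pi(a)e_n,e_n\rangle$ is a polynomial of degree $O(L)$ in the $q^{n_k}$, bounded by $\|a\|$. Apply Lemma 1 in $N$ variables, with $h=0$. It shows that the regularised sums exist, and that the coefficients of $\tau_\eta(a)$ are at most $\mathrm{poly}(L)\|a\|$.

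On polynomials, the operation $p\mapsto\sum^{\rm reg}_{n\le\eta_i}p(s_i\eta+n\alpha_i)$ is the transpose of the $i$-th Demazure operator. Demazure's character formula gives $\tau_\eta(1)=\dim(\eta)$.

We prove (8) by induction on the length of the word. For the empty word the functional is the counit on weight zero. Let $\tau'$ be the functional for the word with its last letter $i$ removed. On weight zero,
$$\tau_\eta(a)=\sum^{\rm reg}_{n\le\eta_i}\tau'_{s_i\eta+n\alpha_i}(a_{(1)})\,\langle\pi_i(a_{(2)})e_n,e_n\rangle .$$

Let $a$ and $b$ have weights $\nu$ and $-\nu$. A term $a'\otimes a''$ of $\Delta a$ contributes only if $a'$ has weight $\nu+l\alpha_i$ for some $l\in\mathbb Z$. Then $\pi_i(a'')$ sends $e_n$ to a multiple of $e_{n'}$, where $n'=n-\nu_i-l$. This multiple is $O(q^n)$ unless $l=0$.

By induction,
$$\tau'_{s_i\eta+n\alpha_i}(b'a')=\tau'_{s_i(\eta-\nu)+n'\alpha_i}(a'b').$$
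So $n\mapsto n'$ matches the summands on the two sides of (8). The upper limit becomes $(\eta-\nu)_i-l$. This is the correct limit when $l=0$. When $l\ne0$ the summand decays exponentially, so the regularised sum does not depend on the limit. ∎

Call a bounded measurable alternating function $\omega$ on $(\mathbb R^r)^{k+1}$ *admissible* if it vanishes whenever some coordinate has the same strict sign at all $k+1$ points. With $v_j=\nu_j+\dots+\nu_k$, put
$$\chi_\omega(a_0,\dots,a_k)=\int_{\mathbb R^r}\tau_\eta(a_0\cdots a_k)\,\omega(\eta-v_0,\dots,\eta-v_k)\,d\eta .$$
The integrand is supported in $|\eta|=O(\max|v_j|)$. So $\chi_\omega$ is continuous on $\mathcal A$.

Moving $a_k$ to the front permutes the $v_j$ cyclically and translates them by $-\nu_k$. By (8), this translation is absorbed by a change of variable in $\eta$. Multiplying two adjacent entries deletes a vertex. Hence $\chi_\omega$ is cyclic, and $b\chi_\omega=-\chi_{\mathrm d\omega}$, where $\mathrm d$ is the Alexander–Spanier coboundary.

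Let $\varepsilon(y_0,\dots,y_r)$ be the orientation sign of the simplex $[y_0,\dots,y_r]$ if $0$ lies in its interior, and zero otherwise. Then $\chi=(-1)^r\chi_\varepsilon$. Since $\mathrm d\varepsilon=0$ in general position, $\chi$ is a continuous cyclic cocycle.

## 8. Proof of Theorem B

Half-space cocycles like those below go back to Roe [R]; see also [LT].

### Step 1: half-space cocycles

Write $T=T_1\times\dots\times T_r$. Let $\mathcal A_j$ be the algebra of matrices $(b_{\eta\eta'})_{\eta,\eta'\in P}$ such that

- $b_{\eta\eta'}\in\mathcal A$ has weight $\eta'-\eta$;
- $b$ is invariant under translations in the last $r-j$ coordinates;
- $b$ decreases rapidly in $\eta-\eta'$ and in $\eta_1,\dots,\eta_j$.

Then $\mathcal A_0=\mathcal A$, and $\mathcal A_j$ is the smooth crossed product by $T_1\times\dots\times T_j$. It has the same K-theory as the C\*-crossed product.

For $u\in[0,1]^r$, formula (8) shows that $\tau^u(b)=\sum_\eta\tau_{\eta+u}(b_{\eta\eta})$ is a trace on $\mathcal A_r$. Let $p_\eta$ be the diagonal matrix units, and put $P_k=\sum_{\eta_k\ge0}p_\eta$. Define on $\mathcal A_j$
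$$\varphi_j^u(b_0,\dots,b_{r-j})=\sum_\sigma\operatorname{sgn}(\sigma)\,\tau^u\big(b_0[P_{\sigma(j+1)},b_1]\cdots[P_{\sigma(r)},b_{r-j}]\big),$$
where $\sigma$ permutes $\{j+1,\dots,r\}$. The product lies in $\mathcal A_r$. The derivations $[P_k,\cdot\,]$ commute, and their values have zero diagonal. So $\varphi_j^u$ is a cyclic cocycle.

Let $h:\mathbb R^r\to\{0,1\}^r$ be the coordinatewise Heaviside map. Directly from the definitions,
$$\int_{[0,1]^r}\varphi_0^u\,du=\pm r!\,\chi_\omega,$$
where $\omega(y_0,\dots,y_r)$ is the signed volume of $[hy_0,\dots,hy_r]$. With $g_w=h-w$, we have $\omega=\int_{(0,1)^r}\varepsilon\circ g_w\,dw$.

In general position the prism formula gives $\varepsilon\circ g_w-\varepsilon=\mathrm d\beta_w$, where
$$\beta_w(y_0,\dots,y_{r-1})=\sum_j(-1)^j\varepsilon(y_0,\dots,y_j,g_wy_j,\dots,g_wy_{r-1}).$$
For $y_j=\eta-v_j$, general position holds for almost all $(\eta,w)$. Since $g_w$ preserves the signs of coordinates, the alternation of $\beta_w$ is admissible. So $\chi$ is cohomologous to $\pm\frac1{r!}\int\varphi_0^u\,du$.

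### Step 2: boundary maps

Since $[P_j,\mathcal A_{j-1}]\subset\mathcal A_j$, the projection $P_j$ defines a Toeplitz index map $\partial_j:K_*(\mathcal A_{j-1})\to K_{*+1}(\mathcal A_j)$. The same construction applies naturally to every $T$-C\*-algebra.

We use its standard description by a pair of homomorphisms. Let $\mathcal J=\{f\in C^\infty(\mathbb R/\mathbb Z,\mathcal A_j):f(0)=0\}$, and consider the split extension $\mathcal Z=\mathcal A_{j-1}\oplus\mathcal J$. Let $\alpha^0:\mathcal A_{j-1}\to\mathcal Z$ be the inclusion, and put
$$\alpha^1(b)=e^{2\pi itP_j}\,b\,e^{-2\pi itP_j}.$$
Then $\alpha^1_*-\alpha^0_*$ takes values in $K_*(\mathcal J)=K_{*+1}(\mathcal A_j)$ and equals $\pm\partial_j$.

Define a cyclic cocycle on $\mathcal Z$ by the formula for $\varphi^u_{j-1}$, with $[P_j,\cdot\,]$ replaced by $d/dt$ and with an integration over $t$. Its pullback by $\alpha^0$ is zero, and its pullback by $\alpha^1$ is $2\pi i\,\varphi^u_{j-1}$.

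Its restriction to $\mathcal J$ is the product of $\varphi_j^u$ with the fundamental cycle of the circle. This product is compatible with suspension in K-theory, up to a nonzero universal constant [ENN].

Iterate, and put $\partial=\partial_r\cdots\partial_1$. We obtain a constant $C_r\ne0$, depending only on $r$, such that
$$\langle\chi,x\rangle=C_r\int_{[0,1]^r}\tau^u(\partial x)\,du\qquad\text{for }x\in K_r(\mathcal A).\tag{9}$$

Steps 1 and 2 apply equally to $C^\infty(T)$, with every $\tau_\eta$ equal to Haar measure. In that case
$$\chi(a_0,\dots,a_r)=\pm\frac1{r!\,(2\pi i)^r}\int_Ta_0\,da_1\cdots da_r,$$
and $\tau^u(\partial x)=\pm\int_T\operatorname{ch}x$. The usual formulas for $\operatorname{ch}$ now show that the right sides in Theorem B equal $\pm C_r^{-1}\langle\chi,x\rangle$. It remains to prove that $\tau^u(\partial x)=\pm\operatorname{Ind}_D(x)$.

### Step 3: deformation to $q=1$

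Let $\mathfrak B$ be the C\*-algebra of sections of the field $(C(G_p))_{p\in[q,1]}$. We use three published results.

1. The evaluations $\mathfrak B\to C(G_p)$ are KK-equivalences (Nagy; see [NT2, §1]).
2. So are the evaluations $\mathfrak B^T\to C(G_p/T)$ [NT3, §6].
3. The operators $D_p$ form a Kasparov $(\mathfrak B,C[q,1])$-module [NT2, §3].

Lift $x$ to $\tilde x\in K_r(\mathfrak B)$, and let $x_1\in K^r(G)$ be its value at $p=1$. Since $G$ is parallelisable, result 3 and the Atiyah–Singer theorem give
$$\operatorname{Ind}_D(x)=\pm\int_G\operatorname{ch}x_1 .$$

Unitarity of the corepresentation matrices shows that $p_0$ is full in $\mathfrak B\rtimes T$. By result 2, evaluation at 1 therefore gives $K_0(\mathfrak B\rtimes T)\cong K^0(G/T)$. The class $[p_\eta]$ corresponds to a homogeneous line bundle, whose first Chern class $c(\eta)$ is linear in $\eta$. These bundles span $K^0(G/T)\otimes\mathbb Q$. So, rationally, $\partial\tilde x=\sum n_\eta[p_\eta]$.

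Evaluate this identity at $q$ and at $1$. Lemma 8 and the Borel–Hirzebruch formula $\dim(\eta)=\pm\int_{G/T}e^{c(\eta+\rho)}$ give
$$\tau^u(\partial x)=\sum_\eta n_\eta\dim(\eta+u)=\pm\int_{G/T}\operatorname{ch}(\partial x_1)\,e^{c(u+\rho)} .$$

At $p=1$, each $\partial_j$ is the family Toeplitz index of the circle bundle $G/T_1\cdots T_{j-1}\to G/T_1\cdots T_j$. By the families index theorem, $\operatorname{ch}(\partial x_1)$ is, up to sign, the integral of $\operatorname{ch}x_1$ over the fibres of $G\to G/T$. The class $c(u+\rho)$ pulls back to zero, because $H^2(G)=0$. Hence
$$\tau^u(\partial x)=\pm\int_G\operatorname{ch}x_1=\pm\operatorname{Ind}_D(x),$$
with a sign independent of $x$ and $u$. Together with (9), this proves the index formulas.

### Step 4: the degree is minimal

We use two facts due to Soibelman (see [NT3, Lemma 2.3 and Theorem 3.1]).

- The $T$-translates of $\pi$ are jointly faithful.
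- The extremal coefficient $t_\lambda=t_{\xi_{w_0\lambda},\xi_\lambda}$ acts under $\pi$ as a compact diagonal contraction. Its only eigenvector with eigenvalue of modulus 1 is $e_0$.

So the spectral projection $p$ of $t_\rho^*t_\rho$ at 1 belongs to $\mathcal A$, and $\tau_\eta(p)=1$. The elements $u_i=t_{\omega_i}p$ are commuting unitaries in $p\mathcal Ap$, of weight $\omega_i$. The seminorms of $u_i^k$ grow polynomially in $|k|$, as one sees by taking powers of approximants of $u_i^{\pm1}$.

We obtain a continuous homomorphism $C^\infty(T)\to\mathcal A$ that pulls $\chi$ back to the cocycle on $C^\infty(T)$ in Step 2. Hence the image of the top-degree Bott class has index $\pm1$.

By Connes' computation of the cyclic cohomology of a manifold [C85], a continuous cyclic cocycle of degree less than $r$ on $C^\infty(T)$ pairs to zero with that class. This completes the proof of Theorem B. ∎
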